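# Uniqueness in law for a degenerate parabolic SPDE with measurable drift: the threshold 3/4

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study nonnegative solutions of
$$\frac{\partial u}{\partial t}=\frac{\Delta}{2}u+b(t,x,u)+u^\gamma\dot W,$$
where $\dot W$ is space–time white noise on $\mathbb R_+\times\mathbb R$. For $1/2\le\gamma<3/4$ we prove existence and uniqueness in law for every bounded Borel drift with $b(t,x,0)\ge0$. In particular, super-Brownian motion is well posed under an arbitrary bounded density-dependent drift of this kind. The value $3/4$ is exact: for $3/4\le\gamma<1$, uniqueness fails for the drift $\mathbf 1(u>0)$. In that range, Hölder continuity of the drift of index $q$ restores uniqueness if $q>4\gamma-3$, and need not do so if $q<4\gamma-3$. The proof applies the cluster count by which Mueller, Mytnik and Perkins obtained nonuniqueness for signed solutions. Here the count shows that disagreement between two coupled nonnegative solutions is too sparse to sustain itself.

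## 1. Introduction

This paper is about regularization by a noise which vanishes at the point where regularization is needed. We consider nonnegative solutions of
$$\frac{\partial u}{\partial t}(t,x)=\frac{\Delta}{2}u(t,x)+b(t,x,u(t,x))+u(t,x)^\gamma\,\dot W(t,x),\qquad u(0,\cdot)=u_0, \tag{1.1}$$
where $1/2\le\gamma<1$ and $\dot W$ is white noise on $\mathbb R_+\times\mathbb R$. By a *drift* we mean a bounded Borel function $b:\mathbb R_+\times\mathbb R\times\mathbb R_+\to\mathbb R$ with $b(t,x,0)\ge0$.

For $b=0$ the law of the solution is unique. This is classical for $\gamma=1/2$, and is due to Mytnik (1998) for $\gamma>1/2$. Our question is:

> For which $\gamma$ is (1.1) well posed in law for every drift?

Some examples show what is at stake.

**Example 1.** Let $b(z)=\mathbf 1(z>0)$ and $u_0=0$. Without noise, both $u=0$ and $u=t$ are solutions. Square-root noise does not help in finite dimensions. The equation $dX=\mathbf 1(X>0)\,dt+\sqrt X\,dB$ with $X_0=0$ is solved by $0$, and also by a multiple of the square of a four-dimensional Bessel process.

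**Example 2.** If the noise is nondegenerate, a bounded drift can be removed locally by Girsanov's theorem. For additive noise even pathwise uniqueness holds; see Gyöngy and Pardoux (1993). For degenerate noise, Girsanov's theorem requires the ratio of drift to noise coefficient to be square integrable. See Dawson (1978), Mueller, Mytnik and Ryzhik (2021), and the pathwise results of Mytnik and Neuman (2015) for $\gamma>3/4$.

**Example 3.** For the Wright–Fisher coefficient $\sqrt{u(1-u)}$ one can go beyond Girsanov's theorem by duality with branching–coalescing particles. This was done by Athreya and Tribe (2000), and by Barnes, Mytnik and Sun (2025), who allow some drifts that are discontinuous at the boundary. Koskela and Tough (2026) reach a wide class of measurable drifts by running a voting scheme along the dual.

**Example 4.** For $\gamma=1/2$, equation (1.1) describes super-Brownian motion with density-dependent immigration and emigration. Mytnik and Weinberger proved well-posedness for a class of irregular drifts, including $b_0\mathbf 1(z=0)+b_1\mathbf 1(z>0)$. Their method adds jumps to the log-Laplace equation. Pathwise uniqueness is not available here: it fails with immigration [Chen (2015)] and even for $b=0$ [Li and Sun (2026)].

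The papers in Examples 3 and 4 are the closest earlier work. In each of them the drift is encoded in a dual process. We know of no result covering all bounded Borel drifts for super-Brownian motion, and of none for $\gamma>1/2$ covering a drift as singular as that of Example 1.

To state our results, let $p_t$ be the Brownian transition density and $S_t$ its semigroup, and write $\langle f,g\rangle=\int fg\,dx$. Let $C_{\rm tem}$ be the space of continuous functions with $\sup_x|f(x)|e^{-\lambda|x|}<\infty$ for all $\lambda>0$, topologized by these norms. A *solution* of (1.1) is a nonnegative adapted process with paths in $C(\mathbb R_+,C_{\rm tem})$ which satisfies the mild form of the equation. It may be defined on any filtered space carrying a white noise. In both theorems $u_0$ is bounded, continuous and nonnegative.

**Theorem 1.1.** (a) *If $1/2\le\gamma<3/4$, then for every drift $b$ equation (1.1) has a solution, and its law is unique.*

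(b) *If $3/4\le\gamma<1$, uniqueness in law fails for $b(z)=\mathbf 1(z>0)$ and $u_0=0$.*

**Theorem 1.2.** *Let $3/4\le\gamma<1$ and $0<q<1$.*

(a) *If $q>4\gamma-3$ and the drift $b$ is $q$-Hölder continuous in $z$, uniformly in $(t,x)$, then (1.1) has a solution, and its law is unique.*

(b) *If $q<4\gamma-3$, uniqueness in law fails for $b(z)=z^q\wedge1$ and $u_0=0$.*

We do not decide the borderline case $q=4\gamma-3>0$, and we do not treat $\gamma<1/2$.

The main idea comes from Mueller, Mytnik and Perkins (2014), cited below as [MMP]. We describe it heuristically. Put
$$a=\frac1{2(1-\gamma)},\qquad \beta=\frac{1+a}{2}. \tag{1.2}$$
Under the noise $u^\gamma\dot W$, a cluster of age $r$ has width $r^{1/2}$, height $r^{a/2}$ and mass $r^\beta$. A small seed of mass $m$ reaches that age with probability of order $mr^{-\beta}$. Bounded immigration puts mass $r^{3/2}$ into a parabolic box of duration $r$. So if $\beta<3/2$, that is, if $\gamma<3/4$, a typical point is unlikely to be covered by recent clusters.

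In [MMP] this sparseness protects a surviving cluster from annihilation by clusters of the other sign. The result is a nonzero signed solution of the equation without drift. We apply the same count to the difference of two nonnegative solutions, in three steps.

*Step 1.* If the drift does not depend on $z$ near $z=0$, uniqueness follows from Mytnik's duality and Girsanov's theorem. Any drift can be approximated by such drifts $\tilde b$, in $L^1$ of the occupation measure of a given solution $u$.

*Step 2.* We couple $u$ with a process $v$ having drift $\tilde b$. The two noises are made to decorrelate wherever $u\ne v$, so that $u-v$ has a noise coefficient of size at least $c|u-v|^\gamma$. As in [MMP], we put the annihilated mass back. This bounds $|u-v|$ by a population whose immigration rate is $|b(u)-\tilde b(v)|$.

*Step 3.* Apart from the approximation error, this immigration occurs only where $u\neq v$. A unit of immigrant mass covers an expected length $O(r^{1/2-\beta})$ at age $r$. This function of $r$ is integrable at $0$ exactly when $\gamma<3/4$, and Gronwall's lemma then shows that the set $\{u\ne v\}$ is small.

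Step 3 resembles disagreement percolation [van den Berg and Maes (1994)]. Coupling an arbitrary solution to a well-posed approximation is also the plan of Kulik and Scheutzow (2020) for nondegenerate equations. For uniqueness in law with irregular noise coefficients, see Han (2026) and Li, Xiong and Yang (2026).

**Remark 1.3.** The upper bound on $\gamma$ enters the proof of Theorem 1.1(a) only through the integrability in Step 3. The bound $\gamma\ge1/2$ is used for the duality and for one application of Hölder's inequality in Section 5.

Section 2 collects standard facts and states two propositions. Section 3 derives parts (a) of both theorems from them. Section 4 builds the coupling and reduces its analysis to a hitting estimate, which is proved in Section 5. The counterexamples are in Section 6. The Appendix carries out Step 1.

## 2. Set-up of equations

Throughout, $\gamma\in[1/2,1)$. Let
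$$\omega(x)=(1+x^2)^{-1},\qquad \|f\|_\omega=\int|f(x)|\,\omega(x)\,dx .$$
We say that an adapted process $X$ with paths in $C(\mathbb R_+,C_{\rm tem})$ has *drift term* $F$ and *noise coefficient* $H$ if
$$X(t,x)=S_tX_0(x)+\int_0^tS_{t-s}F_s(x)\,ds+\int_0^t\!\!\int p_{t-s}(x-y)\,H(s,y)\cdot W(ds,dy). \tag{2.1}$$
Here $F$ and $H$ are predictable, and $W$ is a vector of finitely many independent white noises. Initial values may be random but are always *admissible*. This means that they are $\mathcal F_0$-measurable and $C_{\rm tem}$-valued, with $\sup_xE|X_0(x)|^p<\infty$ for all $p\geq1$.

We use the following standard facts; see Walsh (1986) and Shiga (1994).

**(F1)** Suppose $|F|+|H|\le A(1+|X|)$. Then $\sup_{t\le T,x}E|X(t,x)|^p$ is bounded in terms of $A,T,p$ and the moments of $X_0$. A family of such processes, with common bounds and tight initial values, is tight in $C(\mathbb R_+,C_{\rm tem})$. Equation (2.1) is equivalent to its weak form, in which test functions may depend on time.

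**(F2)** Suppose $F$ and $H$ are predictable random functions of $X(s,y)$, bounded at $0$ and Lipschitz with a deterministic constant. Then (2.1) has a unique solution, given by Picard iteration.

**(F3)** Suppose $X_0\ge0$ and $F=F'+F''$, where $F'$ is bounded and nonnegative and $|F''|+|H|\le L|X|$. Then $X\ge0$.

For (F3), write $H\cdot W=|H|\widetilde W$ with a single white noise $\widetilde W$. Then $X$ solves a linear equation with bounded predictable coefficients, and Shiga's positivity theorem applies.

A convenient Lipschitz approximation of the power function is
$$\vartheta_\varepsilon(z)=\min\{(z^+)^\gamma,\ \varepsilon^{\gamma-1}z^+\},\qquad 0\le(z^+)^\gamma-\vartheta_\varepsilon(z)\le\varepsilon^\gamma .$$

**Lemma 2.1.** *Let $b$ be a drift. Let $X^n\ge0$ converge in law to $X$. Assume that the initial moments and the drift terms $F^n$ are uniformly bounded, and that $\big||H^n|-(X^n)^\gamma\big|\le\varepsilon_n\to0$. Suppose that for all $T,\kappa>0$ there is a bounded Borel function $g(t,x,z)$, continuous in $z$, with*
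$$\limsup_nE\int_0^T\|F^n_t-g(t,\cdot,X^n_t)\|_\omega\,dt+E\int_0^T\|(b-g)(t,\cdot,X_t)\|_\omega\,dt\le\kappa .$$
*Then $X$ has the law of a solution of (1.1).*

*Proof.* Let $\phi\in C_c^\infty(\mathbb R)$. The map $X\mapsto\int_0^\cdot\langle g(s,\cdot,X_s),\phi\rangle ds$ is continuous. Hence the hypothesis gives the joint convergence in law
$$\Big(X^n,\int_0^\cdot\langle F^n_s,\phi\rangle ds\Big)\Rightarrow\Big(X,\int_0^\cdot\langle b(s,\cdot,X_s),\phi\rangle ds\Big).$$
The martingales in the weak form of (2.1) have bounded moments by (F1). Their limit is therefore a martingale with square function $\int_0^t\langle X_s^{2\gamma},\phi^2\rangle ds$. The usual representation theorem provides a white noise on an enlarged space. ∎

Call a drift *regular* if it has the form $f(t,x)+g(t,x,z)$, where $f\ge0$ and, for some $n$, $g$ vanishes unless $|x|\le n$ and $z\ge1/n$.

**Proposition 2.2.** *For a regular drift and any admissible nonnegative initial law, (1.1) has a solution, and its law is unique.*

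The second proposition is the heart of the paper. Fix $q\in[0,1)$ with $q>4\gamma-3$. Equivalently,
$$\theta:=\frac{a(1-q)}2<1. \tag{2.2}$$
The choice $q=0$ is allowed precisely when $\gamma<3/4$. For $0<\eta\le1$ put
$$D_\eta(z)=\min\{1,\ |z|^q,\ |z|/\eta\},$$
where the middle entry is omitted if $q=0$. This function is subadditive.

**Proposition 2.3.** *Let $u\ge0$ have noise coefficient $u^\gamma$ and drift term $B$, with $|B|\le A$. Let $v_0\ge0$ be another admissible initial value on the same space. Let $\tilde b$ be a regular drift which is Lipschitz in $z$, uniformly in $(t,x)$, and satisfies*
$$|\tilde b|\le A,\qquad|\tilde b(t,x,z)-\tilde b(t,x,z')|\le2A|z-z'|^q\quad(z\neq z'). \tag{2.3}$$
*Then on an enlarged space there are processes $v^\varepsilon$ with the following properties.*

(i) *As $\varepsilon\downarrow0$, they converge in law to the solution of (1.1) with drift $\tilde b$ and initial value $v_0$.*

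(ii) *For all sufficiently small $\eta$ and all $0<t\le T$,*
$$\limsup_{\varepsilon\downarrow0}\|ED_\eta(u_t-v_t^\varepsilon)\|_\omega\le C\Big(t^{-\theta}\big\|E|u_0-v_0|\big\|_\omega+\int_0^t(t-s)^{-\theta}\big\|E|B_s-\tilde b(s,\cdot,u_s)|\big\|_\omega ds\Big). \tag{2.4}$$
*The constant $C$ depends only on $\gamma,q,A,T$.*

It is essential that $C$ depends neither on $\eta$ nor on the Lipschitz constant of $\tilde b$.

## 3. Well-posedness: Proofs of Theorems 1.1(a) and 1.2(a)

Write $f(t,x)=b(t,x,0)$. In the setting of Theorem 1.1(a), take $q=0$.

**Uniqueness.** Let $u^1,u^2$ be two solutions, and fix $T$. We first find regular drifts $b_n$, Lipschitz in $z$ and satisfying (2.3) with a common $A$, such that
$$E\int_0^T\|(b-b_n)(t,\cdot,u^i_t)\|_\omega\,dt\to0,\qquad i=1,2. \tag{3.1}$$

Suppose $q=0$. Let $\nu$ be the finite measure on $[0,T]\times\mathbb R\times\mathbb R_+$ given by
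$$\nu(dt,dx,dz)=dt\,\omega(x)\,dx\sum_{i=1,2}P(u^i(t,x)\in dz).$$
The function $b-f$ vanishes on $\{z=0\}$. It is therefore the limit in $L^1(\nu)$ of smooth functions $g_n$ with compact support in $\{z>0\}$ and $|g_n|\le2\sup|b|$. Take $b_n=f+g_n$.

If $q>0$, take
$$b_n(t,x,z)=\mathbf 1(|x|>n)f(t,x)+\mathbf 1(|x|\le n)\int_1^2b\big(t,x,(z-r/n)^+\big)\,dr. \tag{3.2}$$
Then $|b_n-b|\le Cn^{-q}$ for $|x|\le n$, and the other requirements are clear.

Let $v^n$ be the solution with drift $b_n$ and initial value $u_0$. Its law is unique by Proposition 2.2. On $C([0,T],C_{\rm tem})$ consider the continuous metric
$$d(u,v)=\int_0^T\big\|1\wedge|u_t-v_t|\big\|_\omega\,dt .$$
By the Lusin–Souslin theorem it generates the usual Borel sets. Let $\Psi$ be bounded and $1$-Lipschitz for $d$. Apply Proposition 2.3 to $u^i$ with $\tilde b=b_n$ and $v_0=u_0$. Since $1\wedge|z|\le D_\eta(z)$ and $\theta<1$, integrating (2.4) over $t$ gives
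$$|E\Psi(u^i)-E\Psi(v^n)|\le C\,E\int_0^T\|(b-b_n)(t,\cdot,u_t^i)\|_\omega\,dt\to0 .$$
Hence $E\Psi(u^1)=E\Psi(u^2)$, and the two laws agree.

**Existence for Hölder drifts.** Solutions with the drifts (3.2) exist by Proposition 2.2 and are tight by (F1). By Lemma 2.1 with $g=b$, every limit point solves (1.1). This argument works for all $q>0$ and all $\gamma\in[1/2,1)$.

**Existence for Borel drifts.** Let $\gamma<3/4$, and let $u^n$ be the solution with the regular drift
$$b_n=f+(b-f)\mathbf 1(|x|\le n,\ z\ge1/n).$$
These drifts converge to $b$ boundedly and pointwise. Along a subsequence, $u^n$ converges in law to some $u$. Set
$$\nu^n_t(dx,dz)=\omega(x)\,dx\,P(u^n(t,x)\in dz),$$
and define $\nu_t$ from $u$ in the same way. We claim that
$$\nu^n_t\to\nu_t\quad\text{in total variation, for each }t>0. \tag{3.3}$$

Fix $0<r<t$. By Skorokhod's theorem and (F1), we can couple $u^n_{t-r}$ with a copy $v_0$ of $u_{t-r}$ so that
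$$\delta_n:=\big\|E|u^n_{t-r}-v_0|\big\|_\omega\to0 .$$
Realize $v_0$ on an enlargement of the space of $u^n$, conditionally independent of the original space given $u^n_{t-r}$. Include it in $\mathcal F_{t-r}$. Now apply Proposition 2.3 with $q=0$, $\tilde b=0$ and time origin $t-r$. The law of the limiting drift-free solution $v$ does not depend on $n$. Put
$$\mu_r(dx,dz)=\omega(x)\,dx\,P(v(r,x)\in dz).$$

If $g(x,z)$ is Lipschitz and $|g|\le1$, then $|g(x,z)-g(x,z')|\le2D_\eta(z-z')$ for small $\eta$. So (2.4) gives
$$|\nu_t^n(g)-\mu_r(g)|\le C(r^{-\theta}\delta_n+r^{1-\theta}),$$
with $C$ independent of $g$. The same bound therefore holds in total variation. Letting $n\to\infty$ and then $r\downarrow0$ shows that $(\nu^n_t)$ is Cauchy in total variation. Its weak limit is $\nu_t$, which proves (3.3).

Choose a bounded continuous $g$ with $\int_0^T\nu_t(|b-g|)\,dt\le\kappa/2$. By (3.3) and dominated convergence,
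$$\int_0^T\nu^n_t(|b_n-g|)\,dt\to\int_0^T\nu_t(|b-g|)\,dt .$$
Lemma 2.1 now shows that $u$ solves (1.1). ∎

## 4. Coupling and domination: Proof of Proposition 2.3

We use the following form of the cluster count. It is proved in Section 5.

**Lemma 4.1.** *Let $Z\ge0$ have a bounded drift term $F\ge0$ and a noise coefficient $H$ with $|H|\le L(1+Z)$. Assume that*
$$|H|\ge c_0Z^\gamma\quad\text{wherever }Z\ge\delta,$$
*for some $c_0>0$ and $\delta\ge0$. Then for $0<\rho\le1$ and $0<t\le T$,*
$$\big\|E(1\wedge\rho^{-a}Z_t)\big\|_\omega\le C\Big(\frac{\|EZ_0\|_\omega}{(\rho^2+t)^{a/2}}+\int_0^t\frac{\|EF_s\|_\omega}{(\rho^2+t-s)^{a/2}}\,ds+\delta\rho^{-2-a}\Big),$$
*where $C$ depends only on $\gamma,c_0,T$.*

**The coupled noise.** For $u,v\ge0$ put
$$\varsigma(u,v)=\tfrac12\big(|u-v|\wedge v\big)^\gamma,\qquad\Sigma(u,v)=\Big(\sqrt{v^{2\gamma}-\varsigma(u,v)^2},\ \varsigma(u,v)\Big)\in\mathbb R^2 .$$
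Then $|\Sigma(u,v)|=v^\gamma$ and $\Sigma(u,u)=(u^\gamma,0)$. The function $\sqrt{x^2-y^2}$ is Lipschitz on the cone $0\le y\le x/2$. Hence $\Sigma(u,\cdot)$ is $\gamma$-Hölder, uniformly in $u$. Moreover,
$$|\Sigma(u,v)-\Sigma(u,u)|\ge\tfrac14|u-v|^\gamma. \tag{4.1}$$
If $|u-v|\le v$, this follows from the second coordinate. Otherwise $v<u/2$, and the left side is at least $u^\gamma-v^\gamma\ge(1-2^{-1/2})u^\gamma$.

For $0<\varepsilon\le1$, define $\Sigma_\varepsilon(u,\cdot)$ by linear interpolation from the following values. It is $0$ on $(-\infty,0]$, and it equals $\Sigma(u,z-\varepsilon)$ at each point $z\in(u+\varepsilon\mathbb Z)\cap[\varepsilon,\infty)$. Consecutive nodes are between $\varepsilon$ and $2\varepsilon$ apart. So $\Sigma_\varepsilon(u,\cdot)$ has Lipschitz constant at most $C\varepsilon^{\gamma-1}$, and
$$\Sigma_\varepsilon(u,0)=0,\qquad\Sigma_\varepsilon(u,u+\varepsilon)=(u^\gamma,0),\qquad|\Sigma_\varepsilon(u,v)-\Sigma(u,v)|\le C\varepsilon^\gamma\quad(v\geq0). \tag{4.2}$$
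The shift by $\varepsilon$ is what makes the first two identities compatible with a Lipschitz bound when $u$ is small.

Let $W$ be the noise driving $u$, and adjoin independent white noises $W'$ and $W''$. Set $\tilde b(t,x,z)=\tilde b(t,x,0)$ for $z<0$. By (F2) there is a solution of
$$\frac{\partial v^\varepsilon}{\partial t}=\frac\Delta2v^\varepsilon+\tilde b(t,x,v^\varepsilon)+\Sigma_\varepsilon(u,v^\varepsilon)\cdot(\dot W,\dot W'),\qquad v^\varepsilon_0=v_0+\varepsilon .$$
It is nonnegative by (F3). By (4.2), the length of its noise coefficient is within $C\varepsilon^\gamma$ of $(v^\varepsilon)^\gamma$. Part (i) now follows from (F1), Lemma 2.1 and Proposition 2.2.

**The dominating population.** Let $w=v^\varepsilon-u-\varepsilon$. It starts from $v_0-u_0$. Its drift term and noise coefficient are
$$F=\tilde b(t,x,v^\varepsilon)-B,\qquad G=\Sigma_\varepsilon(u,v^\varepsilon)-\Sigma_\varepsilon(u,u+\varepsilon).$$
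The Lipschitz bound allows us to write $G=w\Gamma$, with $\Gamma$ predictable and $|\Gamma|\le C\varepsilon^{\gamma-1}$. By (4.1) and (4.2),
$$|G|\ge\tfrac14|w|^\gamma-C\varepsilon^\gamma. \tag{4.3}$$

Use (F2) again to solve
$$\frac{\partial Z}{\partial t}=\frac\Delta2Z+|F|+Z\,\Gamma\cdot(\dot W,\dot W')+\vartheta_\varepsilon(Z-|w|)\,\dot W'',\qquad Z_0=|w_0| .$$
The excess $Z-|w|$ plays the role of the ghost mass in [MMP, Section 2]. Each of the processes $Z\pm w$ has a nonnegative initial value and the nonnegative drift term $|F|\pm F$. Since $(Z-|w|)^+\le|Z\pm w|$, its noise coefficient is bounded by $C\varepsilon^{\gamma-1}|Z\pm w|$. So (F3) gives
$$Z\ge|w| .$$
Consequently the noise coefficient $H$ of $Z$ satisfies
$$\sqrt2\,|H|\ge|G|+\vartheta_\varepsilon(Z-|w|)\ge\tfrac14\big(|w|^\gamma+(Z-|w|)^\gamma\big)-C\varepsilon^\gamma\ge\tfrac14Z^\gamma-C\varepsilon^\gamma .$$
Thus Lemma 4.1 applies to $Z$, with $c_0=1/12$ and $\delta=C\varepsilon$.

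**The Gronwall argument.** Take $\eta$ so small that $2A/\eta$ exceeds the Lipschitz constant of $\tilde b$. Then (2.3) gives $|\tilde b(t,x,z)-\tilde b(t,x,z')|\le2AD_\eta(z-z')$, and hence
$$|F|\le|B-\tilde b(t,x,u)|+2AD_\eta(w)+2A\varepsilon/\eta. \tag{4.4}$$

We next check that
$$\|ED_\eta(Z_t)\|_\omega\le C\Big(t^{-\theta}\|EZ_0\|_\omega+\int_0^t(t-s)^{-\theta}\big\|E|F_s|\big\|_\omega\,ds\Big)+C_\eta\varepsilon, \tag{4.5}$$
with $C$ independent of $\eta$ and $\varepsilon$. If $q=0$, this is Lemma 4.1 with $\rho^a=\eta$. If $q>0$, choose $J$ with $2^{-Ja(1-q)}\le\eta$. Then for $z\ge0$ and $r>0$,
$$D_\eta(z)\le C\sum_{j=0}^J2^{-jaq}\,(1\wedge2^{ja}z),\qquad\sum_{j\ge0}2^{-jaq}(4^{-j}+r)^{-a/2}\le Cr^{-\theta}.$$
So (4.5) follows by summing Lemma 4.1 over $\rho=2^{-j}$, $0\le j\le J$.

Let $Q(t)=\|ED_\eta(w_t)\|_\omega$, a bounded function, and let $e(s)=\|E|B_s-\tilde b(s,\cdot,u_s)|\|_\omega$. From $|w|\le Z$, (4.4) and (4.5) we obtain
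$$Q(t)\le Ct^{-\theta}\big\|E|u_0-v_0|\big\|_\omega+C\int_0^t(t-s)^{-\theta}\big(e(s)+Q(s)\big)\,ds+C'\varepsilon .$$
Here $C'$ may depend on $\eta$, but $C$ does not. Since $\theta<1$, the singular Gronwall lemma [Henry (1981), Lemma 7.1.1] removes $Q$ from the right side, at the cost of larger constants. Finally, $D_\eta(u-v^\varepsilon)\le D_\eta(w)+\varepsilon/\eta$. Letting $\varepsilon\downarrow0$ proves (2.4). ∎

## 5. Sparseness of the clusters: Proof of Lemma 4.1

In [MMP, Section 7] the probability that old clusters reach a given point is bounded by summing over dyadic parabolic boxes. Our immigration is random and may depend on the population, so we build the dyadic sum into a Lyapunov function. The use of a power-type noise with Hölder's inequality to control supports goes back to Mueller and Perkins (1992) and Krylov (1997).

Fix $t$, $y$ and $\rho$. For $0\le s<t$ put
$$d=d(s,x)=\big(t-s+(x-y)^2\big)^{1/2},\qquad\rho_k=2^k\rho\quad(k\ge0).$$
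Let $\chi:\mathbb R_+\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[4,\infty)$. Define
$$\phi_k(s,x)=\rho_k^{-1-a}\chi(d^2/\rho_k^2),\qquad\phi_*(s,x)=\rho^{-a}p_{t-s}(x-y)\,\chi(4d^2/\rho^2).$$
Let $\mathcal L=\partial_s+\Delta/2$. Then
$$|\mathcal L\phi_k|\le C\rho_k^{-3-a}\mathbf 1(d\le\rho_{k+1}),\qquad|\mathcal L\phi_*|\le C\rho^{-3-a}\mathbf 1(d\le\rho). \tag{5.1}$$
For the second bound, note that $\mathcal L$ annihilates the heat kernel. On the region $\rho/2\le d\le\rho$, that kernel and its spatial derivative are $O(\rho^{-1})$ and $O(\rho^{-2})$, respectively.

For a constant $N\ge1$ to be chosen below, set
$$m_k(s)=N\langle Z_s,\phi_k(s)\rangle,\qquad n_k(s)=N\rho_k^{-1-a}\int_{\{d\le\rho_k\}}Z(s,x)\,dx .$$
Then
$$n_k\le m_k\le2^{1+a}n_{k+1}. \tag{5.2}$$
Let $\psi(m)=\int_0^m(1+x^{2-2\gamma})^{-1}dx$. This function is concave, with $0<\psi'\le1$ and $\psi(m)\ge\log(1+m/2)$. Also
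$$-\psi''(m)\ge\tfrac{2-2\gamma}{25}\,m^{1-2\gamma},\qquad0<m\le4. \tag{5.3}$$
For an integer $K\geq1$ define
$$\Phi_s=\langle Z_s,\phi_*(s)\rangle+\sum_{k=0}^K\psi(m_k(s)),\qquad\tau=\inf\{s:\Phi_s\ge1\}.$$
Before time $\tau$ we have $m_k\le4$ for all $k\le K$.

Since $\psi'$ is absolutely continuous, Itô's formula applies, by the Itô–Tanaka and occupation formulas. It shows that $\Phi$ is a continuous local martingale plus an absolutely continuous process. By (5.1), the derivative of the latter is at most
$$\Big\langle F_s,\ \phi_*+N\sum_{k=0}^K\phi_k\Big\rangle+C_1\sum_{k=0}^{K+1}\rho_k^{-2}n_k-\sum_{k=0}^KI_k, \tag{5.4}$$
where $C_1$ does not depend on $N$, and
$$I_k=\tfrac12|\psi''(m_k)|\,N^2\langle|H_s|^2,\phi_k^2\rangle\,\mathbf 1(m_k>0).$$
We show that the last sum in (5.4) absorbs the middle one.

Define $\tilde n_k$ like $n_k$, with $(Z-\delta)^+$ in place of $Z$. The set $\{x:d\le\rho_k\}$ has length at most $2\rho_k$. Hence
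$$n_k-2N\delta\rho_k^{-a}\le\tilde n_k\le m_k. \tag{5.5}$$
By the hypothesis on $H$ and Hölder's inequality,
$$N^2\langle|H_s|^2,\phi_k^2\rangle\ge c_0^2N^2\rho_k^{-2-2a}(2\rho_k)^{1-2\gamma}\Big(\frac{\rho_k^{1+a}\tilde n_k}N\Big)^{2\gamma}\ge\tfrac12c_0^2N^{2-2\gamma}\rho_k^{-2}\,\tilde n_k^{2\gamma}.$$
The last step uses $2a(1-\gamma)=1$.

For $m,\lambda>0$ and $n\ge0$ we have
$$m^{1-2\gamma}n^{2\gamma}\ge\lambda^{2\gamma-1}(n-\lambda m),$$
as one sees by considering $n\ge\lambda m$ and $n<\lambda m$ separately. Take $\lambda=2^{-4-a}$. By (5.3), before time $\tau$,
$$I_k\ge\Lambda\rho_k^{-2}(\tilde n_k-\lambda m_k),\qquad\Lambda=c(\gamma,c_0)N^{2-2\gamma}.$$
This also holds when $m_k=0$, since both sides then vanish. By (5.2),
$$\lambda\rho_k^{-2}m_k\le\tfrac12\rho_{k+1}^{-2}n_{k+1}.$$
Summing over $k$ and using (5.5) gives
$$\sum_{k=0}^KI_k\ge\frac\Lambda2\sum_{k=0}^K\rho_k^{-2}n_k-\frac\Lambda2\rho_{K+1}^{-2}n_{K+1}-4\Lambda N\delta\rho^{-2-a}.$$
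Because $\gamma<1$, we can fix $N=N(\gamma,c_0)$ so that $\Lambda\ge2C_1$.

Now put
$$h(r,x)=(\rho^2+r+x^2)^{-\beta}+\rho^{-a}p_r(x)\mathbf 1(r\le\rho^2,\ |x|\le1).$$
Summing a geometric series shows that
$$\phi_*(s,x)+N\sum_k\phi_k(s,x)\le Ch(t-s,y-x).$$
So before time $\tau$, the expression (5.4) is at most
$$C\big(\langle F_s,h(t-s,y-\cdot)\rangle+\rho_{K+1}^{-2}n_{K+1}(s)+\delta\rho^{-2-a}\big).$$
Also $\Phi_0\le C\langle Z_0,h(t,y-\cdot)\rangle$, since $\psi(m)\le m$.

For $s<t$ we have
$$1\wedge\langle Z_s,\phi_*(s)\rangle\le\Phi_{s\wedge\tau}.$$
Take expectations, using localization and Fatou's lemma. As $s\uparrow t$, the left side tends to $1\wedge\rho^{-a}Z(t,y)$. By (F1), $\sup_{s<t}En_{K+1}(s)\to0$ as $K\to\infty$. Therefore
$$E\big(1\wedge\rho^{-a}Z(t,y)\big)\le C\Big(\langle EZ_0,h(t,y-\cdot)\rangle+\int_0^t\langle EF_s,h(t-s,y-\cdot)\rangle\,ds+\delta\rho^{-2-a}\Big). \tag{5.6}$$

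It remains to integrate (5.6) against $\omega(y)\,dy$. Write $\ell=(\rho^2+r)^{1/2}$. Since $\beta\ge1$,
$$(\ell^2+x^2)^{-\beta}\le\ell^{-a}\,\frac{\ell}{\ell^2+x^2}.$$
The semigroup property of the Cauchy kernel gives
$$\int\frac{\ell}{\ell^2+(y-x)^2}\,\omega(y)\,dy=\frac{\pi(1+\ell)}{(1+\ell)^2+x^2}\le\pi(1+\ell)\,\omega(x).$$
For the second term of $h$, use $\omega(y)\le3\omega(x)$ when $|x-y|\le1$. Altogether,
$$\int h(r,y-x)\,\omega(y)\,dy\le C(\rho^2+r)^{-a/2}\omega(x),\qquad0<r\le T,$$
and the lemma follows. ∎

## 6. Counterexamples: Proofs of Theorems 1.1(b) and 1.2(b)

In both cases $b(0)=0$, so $u\equiv0$ is a solution. We construct a second one. In this section $a\ge2$, and $\|\cdot\|_2$ denotes the norm of $L^2(P)$.

*Proof of Theorem 1.1(b).* Let $u^\varepsilon\ge0$ solve
$$\frac{\partial u^\varepsilon}{\partial t}=\frac\Delta2u^\varepsilon+1+\vartheta_\varepsilon(u^\varepsilon)\dot W,\qquad u^\varepsilon_0=0 .$$
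Then $Eu^\varepsilon(r,x)=r$. By Itô's isometry and Jensen's inequality, the function $V(r)=\sup_{s\le r,x}Eu^\varepsilon(s,x)^2$ satisfies
$$V(r)\le r^2+r^{1/2}V(r)^\gamma .$$
Hence $V(r)\le C(r^2+r^a)\le Cr^2$ for $r\le1$. The Paley–Zygmund inequality gives
$$P(u^\varepsilon(r,x)\ge r/2)\ge c>0,$$
with $c$ independent of $\varepsilon$, $x$ and $r\le1$.

Fix $t>0$ and $r<t\wedge1$. By (F3), $u^\varepsilon$ dominates the solution restarted from $0$ at time $t-r$, and that solution is independent of $\mathcal F_{t-r}$. Thus
$$P\big(u^\varepsilon(t,x)\ge r/2\mid\mathcal F_{t-r}\big)\ge c .$$
Let $u$ be a limit point as $\varepsilon\downarrow0$. By Lemma 2.1 it solves (1.1) with drift $1$. Test the last inequality against bounded continuous nonnegative functions of the path up to time $t-r$. Since the event in question is closed, we may pass to the limit and obtain
$$P\big(u(t,x)>0\mid\mathcal F^u_{t-r}\big)\ge c .$$
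Now let $r\downarrow0$. By continuity of paths and martingale convergence, the left side tends to $\mathbf 1(u(t,x)>0)$. So $u(t,x)>0$ a.s. By Fubini's theorem, $u$ also solves (1.1) with drift $\mathbf 1(z>0)$. ∎

*Proof of Theorem 1.2(b).* Let $g(t)=((1-q)t)^{1/(1-q)}$, so that $g'=g^q$. Put $g_\varepsilon(t)=g(t+\varepsilon)$. We work on the range $t+\varepsilon\le1$, where $g_\varepsilon\le1$. By Section 3 there is a solution $u^\varepsilon$ with drift $b(z)=z^q\wedge1$ and constant initial value $g(\varepsilon)$.

The function $U(t)=\sup_{s\le t,x}\|u^\varepsilon(s,x)\|_2$ satisfies
$$U(t)\le g(\varepsilon)+tU(t)^q+t^{1/4}U(t)^\gamma .$$
The assumption $q<4\gamma-3$ says that $1/(1-q)<a/2$. Hence
$$U(t)\le C\big(g(\varepsilon)+t^{1/(1-q)}+t^{a/2}\big)\le Cg_\varepsilon(t).$$
The stochastic integral in the mild equation therefore has $L^2$ norm at most
$$Ct^{1/4}g_\varepsilon(t)^\gamma\le C(t+\varepsilon)^\kappa g_\varepsilon(t),\qquad\kappa=\frac14-\frac{1-\gamma}{1-q}>0 .$$

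Since $b$ is concave and nondecreasing with $b(0)=0$,
$$|b(z)-b(g_\varepsilon)|\le\frac{g_\varepsilon'}{g_\varepsilon}\,|z-g_\varepsilon|,\qquad z\ge0 .$$
So $e(t)=\sup_x\|u^\varepsilon(t,x)-g_\varepsilon(t)\|_2$ satisfies
$$e(t)\le C(t+\varepsilon)^\kappa g_\varepsilon(t)+I(t),\qquad I(t)=\int_0^t\frac{g_\varepsilon'(s)}{g_\varepsilon(s)}\,e(s)\,ds .$$
Almost everywhere,
$$\Big(\frac I{g_\varepsilon}\Big)'=\frac{g_\varepsilon'}{g_\varepsilon^2}\,(e-I)\le C(t+\varepsilon)^{\kappa-1}.$$
It follows that $e(t)\le C(t+\varepsilon)^\kappa g_\varepsilon(t)$.

By Lemma 2.1, a limit point $u$ as $\varepsilon\downarrow0$ solves (1.1) with $u_0=0$. By Fatou's lemma,
$$\|u(t,x)-g(t)\|_2\le Ct^\kappa g(t).$$
For small $t$ this is incompatible with $u\equiv0$. ∎

## Appendix. Duality and change of measure: Proof of Proposition 2.2

First let the drift be $f(t,x)\ge0$. Existence follows from (F2), (F3) and Lemma 2.1, using the coefficients $\vartheta_\varepsilon$. For uniqueness we use the approximate duality of Mytnik (1998). We include the argument because we need it with immigration and without decay at infinity.

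**The dual process.** For $\gamma>1/2$ there is a constant $c_\gamma$ such that
$$z^{2\gamma}=c_\gamma\int_0^\infty(e^{-\lambda z}-1+\lambda z)\lambda^{-1-2\gamma}d\lambda,\qquad z\ge0 .$$
Put $\pi_n(d\lambda)=c_\gamma\lambda^{-1-2\gamma}\mathbf 1(\lambda>1/n)\,d\lambda$ and $\kappa_n=\int\lambda\,\pi_n(d\lambda)$. Then
$$z^{2\gamma}=\kappa_nz+\int(e^{-\lambda z}-1)\,\pi_n(d\lambda)+R_n(z),\qquad0\le R_n(z)\le Cn^{2\gamma-2}z^2. \tag{A.1}$$
For $\gamma=1/2$, (A.1) holds with $\pi_n=0$, $\kappa_n=1$ and $R_n=0$.

For a finite measure $\mu$ on $\mathbb R$, the log-Laplace equation
$$Y_r=S_r\mu-\frac{\kappa_n}2\int_0^rS_{r-r'}(Y_{r'}^2)\,dr' \tag{A.2}$$
has a unique nonnegative solution [Fleischmann (1988)]. It is bounded by $S_r\mu$, so $\int_0^r\langle Y_{r'}^2,1\rangle dr'<\infty$.

Fix a nonzero $\phi\ge0$ in $C_c^\infty(\mathbb R)$, and let $m=\langle\phi,1\rangle$. Let $Y=Y^n$ start at $\phi$ and follow (A.2) between jumps. It jumps by $\lambda\delta_x$ at rate $\frac12Y_r(x)^2\,dx\,\pi_n(d\lambda)$. To construct it, take a Poisson process of jump sizes with intensity $\frac12\pi_n$, and run it with the clock
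$$\mathcal A_r=\int_0^r\langle Y_{r'}^2,1\rangle\,dr' .$$
Each jump is placed according to the density proportional to $Y_r^2$. Then
$$\langle Y_r,1\rangle=m+L_n(\mathcal A_r),$$
where $L_n$ is a compound Poisson process with Lévy measure $\frac12\pi_n$ and added drift $-\kappa_n/2$. Since the mass is nonnegative, $\mathcal A$ never exceeds the hitting time $T_n$ of $-m$ by $L_n$.

We have $Ee^{-\zeta L_n(1)}=e^{\Psi_n(\zeta)}$, where $\Psi_n(\zeta)=\frac12(\zeta^{2\gamma}-R_n(\zeta))\ge\Psi_1(\zeta)>0$ for $\zeta>0$. Optional stopping gives $Ee^{-\Psi_n(\zeta)T_n}=e^{-\zeta m}$, and so
$$P(T_n\ge k)\le\frac{\zeta m}{1-e^{-k\Psi_1(\zeta)}}\qquad\text{for all }\zeta>0. \tag{A.3}$$
Thus the $T_n$ are finite and tight. In particular, $Y$ has finitely many jumps.

**The duality identity.** Let $u$ be a solution with drift $f$, independent of $Y$. Fix $s<t$ and an $\mathcal F_s$-measurable random variable $\xi\in[0,1]$. For $0\le r\le t-s$ put
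$$\mathcal E_r=\xi\exp\Big(-\langle u_{t-r},Y_r\rangle-\int_0^r\langle f_{t-r'},Y_{r'}\rangle\,dr'\Big),\qquad J(r)=E^u\mathcal E_r\in[0,1],$$
where $E^u$ integrates with the path of $Y$ held fixed.

Between jumps of $Y$, combine the mild equation for $u$ with (A.2). The stochastic Fubini theorem applies by (F1) and the square integrability of $Y$. Itô's formula then gives
$$J'(r)=\tfrac12E^u\big[\mathcal E_r\,\langle\kappa_nu_{t-r}-u_{t-r}^{2\gamma},\,Y_r^2\rangle\big].$$
A jump $\lambda\delta_x$ at time $r$ changes $J$ by $E^u[\mathcal E_{r-}(e^{-\lambda u(t-r,x)}-1)]$. Compensating the jumps and using (A.1), we find that
$$J(r)+\frac12\int_0^rE^u\big[\mathcal E_{r'}\langle R_n(u_{t-r'}),Y_{r'}^2\rangle\big]\,dr'$$
is a martingale when stopped at the time $\mathcal A$ reaches $k$. By (A.1) and (F1),
$$|EJ(t-s)-J(0)|\le Cn^{2\gamma-2}k+P(T_n\ge k).$$
Let $n\to\infty$ and then $k\to\infty$, using (A.3). We obtain
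$$E\big[\xi e^{-\langle u_t,\phi\rangle}\big]=\lim_{n\to\infty}E\Big[\xi\exp\Big(-\langle u_s,Y^n_{t-s}\rangle-\int_0^{t-s}\langle f_{t-r},Y^n_r\rangle\,dr\Big)\Big].$$
The law of $Y^n$ does not depend on the solution $u$. By induction on the number of time points, the initial law therefore determines all finite-dimensional distributions of $u$.

**Regular drifts.** Now let $u$ solve (1.1) with a regular drift $f+g$. Put $\Theta=g(t,x,u)/u^\gamma$, with $\Theta=0$ where $g=0$. This field is bounded and is supported in a fixed spatial interval. Hence
$$\frac{dQ}{dP}=\exp\Big(-\int_0^T\!\!\int\Theta\,dW-\frac12\int_0^T\!\!\int\Theta^2\,dx\,dt\Big)$$
defines an equivalent probability measure, with the same restriction to $\mathcal F_0$. Under $Q$, the process $u$ solves the equation with drift $f$ up to time $T$, driven by a white noise $W^Q$. Its $Q$-law is therefore unique.

The martingale measure $M=u^\gamma W^Q$ is determined by the path of $u$. So are $\Theta$ and $\iint\Theta\,dW^Q=\iint\Theta u^{-\gamma}dM$. Thus $dP/dQ$ is a measurable function of $u$, and the $P$-law is unique as well. The reverse change of measure gives existence on each interval $[0,T]$. These laws are consistent by uniqueness, which completes the proof. ∎

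## References

Athreya, S. and Tribe, R. (2000). Uniqueness for a class of one-dimensional stochastic PDEs using moment duality. *Ann. Probab.* **28** 1711–1734.

Barnes, C., Mytnik, L. and Sun, Z. (2025). Wright–Fisher stochastic heat equations with irregular drifts. *Probab. Theory Related Fields.*

van den Berg, J. and Maes, C. (1994). Disagreement percolation in the study of Markov fields. *Ann. Probab.* **22** 749–763.

Chen, Y.-T. (2015). Pathwise nonuniqueness for the SPDEs of some super-Brownian motions with immigration. *Ann. Probab.* **43** 3359–3467.

Dawson, D. A. (1978). Geostochastic calculus. *Canad. J. Statist.* **6** 143–168.

Fleischmann, K. (1988). Critical behavior of some measure-valued processes. *Math. Nachr.* **135** 131–147.

Gyöngy, I. and Pardoux, É. (1993). On quasi-linear stochastic partial differential equations. *Probab. Theory Related Fields* **94** 413–425.

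Han, Y. (2026). Weak uniqueness for the stochastic heat equation with nondegenerate diffusion: the full Hölder regime. arXiv:2611.07310.

Henry, D. (1981). *Geometric Theory of Semilinear Parabolic Equations.* Lecture Notes in Math. **840**. Springer.

Koskela, J. and Tough, O. (2026). Well-posedness for Wright–Fisher SPDEs with measurable drift. arXiv:2609.23518.

Krylov, N. V. (1997). On a result of C. Mueller and E. Perkins. *Probab. Theory Related Fields* **108** 543–557.

Kulik, A. and Scheutzow, M. (2020). Well-posedness, stability and sensitivities for stochastic delay equations: a generalized coupling approach. *Ann. Probab.* **48** 3041–3076.

Li, P.-S. and Sun, Z. (2026). Pathwise nonuniqueness among nonnegative solutions to the density SPDE of super-Brownian motion. arXiv:2612.17220.

Li, P.-S., Xiong, J. and Yang, X. (2026). Well-posedness and particle approximation for a stochastic heat equation with density-dependent branching noise. arXiv:2612.06210.

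Mueller, C., Mytnik, L. and Perkins, E. (2014). Nonuniqueness for a parabolic SPDE with $\frac34-\varepsilon$-Hölder diffusion coefficients. *Ann. Probab.* **42** 2032–2112.

Mueller, C., Mytnik, L. and Ryzhik, L. (2021). The speed of a random front for stochastic reaction-diffusion equations with strong noise. *Comm. Math. Phys.* **384** 699–732.

Mueller, C. and Perkins, E. (1992). The compact support property for solutions to the heat equation with noise. *Probab. Theory Related Fields* **93** 325–358.

Mytnik, L. (1998). Weak uniqueness for the heat equation with noise. *Ann. Probab.* **26** 968–984.

Mytnik, L. and Neuman, E. (2015). Pathwise uniqueness for the stochastic heat equation with Hölder continuous drift and noise coefficients. *Stochastic Process. Appl.* **125**. arXiv:1405.4630.

Mytnik, L. and Weinberger, J. Preprint on super-Brownian motion with irregular drift.

Shiga, T. (1994). Two contrasting properties of solutions for one-dimensional stochastic partial differential equations. *Canad. J. Math.* **46** 415–437.

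Walsh, J. B. (1986). An introduction to stochastic partial differential equations. Lecture Notes in Math. **1180** 265–439. Springer.
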